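\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Link}{Link}
\DeclareMathOperator{\Star}{Star}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
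\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ww}{\mathbf{w}}

\title{Rigid graph products of finite-dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove rigidity theorems for graph products of finite-dimensional von Neumann algebras over graphs of girth at least five. These algebras are strongly solid, have the Haagerup property and include the factors of many hyperbolic groups. For an infinite class of graphs and sufficiently noncommutative vertex algebras, such as large matrix algebras or group algebras of large symmetric groups, every stable isomorphism comes from an isomorphism of graphs and of vertex algebras, up to one unitary. In particular the fundamental group is trivial and the outer automorphism group can be computed. For a wider class, which contains all polygons of large finite groups, we show that the outer automorphism group is a Lie group and obtain unique free product decompositions. The proofs rest on a local rigidity theorem, derived from the angles between the relative commutants of the vertex algebras.
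\end{abstract}

\maketitle

\section{Introduction}

A recurring question in Popa's deformation/rigidity theory is whether a II$_1$-factor remembers the pieces from which it was assembled. For tensor products and free products the first answers were given in \cite{OP04,Oz06,IPP08}. Graph products \cite{Ml04,CF17} interpolate between these two constructions. To a finite simple graph $\Gamma$ and tracial von Neumann algebras $A_v$, $v\in\Gamma$, they attach an algebra $M_\Gamma$ in which two vertex algebras commute if their vertices share an edge and are free otherwise. The model for a rigidity theorem is Green's result \cite{Gr90} that a graph product of cyclic groups of prime order determines the graph and the vertex groups.

Borst, Caspers and Chen \cite{BCC24} obtained a von Neumann algebraic counterpart for rigid graphs and non-amenable vertex factors with property strong (AO). Related theorems are in \cite{CDD22,DV25}, and Horbez and Ioana \cite{HI25} treat arbitrary diffuse vertex algebras. In these works rigidity comes from property (T) or from diffuse subalgebras with a non-amenable commutant. Finite-dimensional vertex algebras, the setting of Green's theorem, are listed as an open case in \cite[Section 1.2]{HI25}. If the $A_v$ are finite-dimensional and $\Gamma$ has girth at least $5$, then $M_\Gamma$ has the Haagerup property \cite{CF17} and is strongly solid \cite[Theorem G]{BCC24}, so both sources of rigidity are absent. There is also real flexibility nearby. The graph product of copies of $\ZZ/2\ZZ$ over such a cycle is virtually a surface group. Hyperbolic surface groups give free group factors \cite{Sh26}, and an isomorphism between all free group factors has been announced in \cite{OAI26}.

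This paper shows that rigidity returns when the vertex algebras are large. We first describe the graphs and the algebras.

Following \cite{BKS08}, a finite graph $\Gamma$ is \emph{atomic} if it is connected, has girth at least $5$, has no vertex with fewer than two neighbours, and $\Gamma\setminus\Star(v)$ is connected for every $v$. Cycles of length at least $5$ are atomic. We call $\Gamma$ \emph{strongly atomic} if moreover $\Gamma\setminus\{w\}$ is atomic for every $w$. Examples are the Petersen graph and the incidence graphs of finite projective planes.

For a finite-dimensional tracial algebra $A=\bigoplus_s\Mat_{n_s}(\CC)$ with minimal central projections $1_s$ we put
\[
\omega(A)=\max_s\frac{\tau(1_s)}{n_s},\qquad \nu(A)=\sum_s\frac{\tau(1_s)}{n_s^2}.
\]
Thus $\omega(A)$ is the largest trace of a minimal projection, and $\omega(A)^2\le\nu(A)$. We have $\nu(\Mat_k(\CC))=k^{-2}$. For a finite group $G$ we have $\omega(\calL(G))\le|G|^{-1/2}$, and $\nu(\calL(G))$ is the probability that two elements of $G$ commute.

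The proofs produce constants $\varepsilon_d,\varepsilon_d'>0$ for each integer $d$. A graph product of finite-dimensional algebras over an atomic graph with $d$ vertices is called \emph{thick} if $\omega(A_v)\le\varepsilon_d$ for all $v$, and \emph{very thick} if $\nu(A_v)\le\varepsilon_d'$ for all $v$. Very thick graph products are thick, and thick graph products are full II$_1$-factors.

\subsection{Unique graph product decomposition}
Our main result describes all stable isomorphisms. We write $\Aut(\Gamma;A)$ for the group of graph automorphisms $\alpha$ with $(A_{\alpha(v)},\tau)\cong(A_v,\tau)$ for all $v$.

\begin{theoremx}[Theorem \ref{thm:main} and Corollary \ref{cor:out}]\label{A}
Let $M_\Gamma$ and $N_\Lambda$ be very thick graph products over strongly atomic graphs, with vertex algebras $A_v$ and $B_w$. Let $\theta:M_\Gamma\to N_\Lambda^t$ be a $*$-isomorphism. Then $t=1$, and there are a graph isomorphism $\alpha:\Gamma\to\Lambda$ and a unitary $z\in N_\Lambda$ such that
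\[
\theta(A_v)=zB_{\alpha(v)}z^*\qquad\text{for all }v\in\Gamma.
\]
Consequently $M_\Gamma$ has trivial fundamental group, and
\[
\Out(M_\Gamma)\cong\Big(\prod_{v\in\Gamma}\Aut(A_v,\tau)\Big)\rtimes\Aut(\Gamma;A).
\]
\end{theoremx}

This is the conclusion that \cite{HI25} reaches for II$_1$-factors placed on atomic graphs. Graph products of finite groups over these graphs are hyperbolic \cite{Me96}. An isomorphism between the algebras of two finite groups preserves the canonical trace, so Theorem \ref{A} gives the following.

\begin{corollaryx}\label{B}
Let $G_\Gamma$ and $H_\Lambda$ be graph products of finite groups $G_v$, $H_w$ over strongly atomic graphs. Suppose that the commuting probabilities of the vertex groups are at most $\varepsilon'_{|\Gamma|}$ and $\varepsilon'_{|\Lambda|}$ respectively. Then $\calL(G_\Gamma)$ and $\calL(H_\Lambda)$ are stably isomorphic if and only if there is a graph isomorphism $\alpha$ with $\calL(G_v)\cong\calL(H_{\alpha(v)})$ for all $v$. If the vertex groups are symmetric groups, this happens if and only if the hyperbolic Coxeter groups $G_\Gamma$ and $H_\Lambda$ are isomorphic.
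\end{corollaryx}

The graph is recovered under weaker hypotheses.

\begin{theoremx}[Theorem \ref{thm:graph}]\label{C}
Let $M_\Gamma$ and $N_\Lambda$ be thick graph products of non-abelian algebras $A_v$ and $B_w$. If they are stably isomorphic, there is a graph isomorphism $\alpha:\Gamma\to\Lambda$ such that $A_v$ and $B_{\alpha(v)}$ have the same number of matrix blocks of size $n$, for every $v$ and every $n\ge2$.
\end{theoremx}

This classifies the thick graph products of matrix algebras, and of algebras of perfect groups, over all atomic graphs. For cycles the groups in question are lattices in Bourdon's hyperbolic buildings \cite{Bo97}.

\subsection{Symmetry groups}
Connes \cite{Co80} showed that property (T) forces the outer automorphism group and the fundamental group to be countable. We obtain a statement of this kind in the presence of the Haagerup property.

\begin{theoremx}[Theorem \ref{thm:lie}]\label{D}
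Let $M_\Gamma$ be a thick graph product. Then the compact group $\prod_v\Inn(A_v)$ is an open subgroup of countable index in $\Out(M_\Gamma)$, and the fundamental group of $M_\Gamma$ is countable. In particular $\Out(M_\Gamma)$ is countable if all $A_v$ are abelian.
\end{theoremx}

\subsection{Unique free product decomposition}
Kurosh type theorems for II$_1$-factors go back to \cite{Oz06,IPP08}; see also \cite{HU16} and \cite[Theorem E]{BCC24}. For Coxeter groups, the number of free factors is recovered in \cite{DHKT26} when these factors are non-amenable and not relatively hyperbolic.

\begin{theoremx}[Theorem \ref{thm:kurosh}]\label{E}
Let $M_1,\dots,M_m$ and $N_1,\dots,N_n$ be thick graph products with $M_1*\dots*M_m=N_1*\dots*N_n$. Then $m=n$ and, after a permutation, $M_i$ is unitarily conjugate to $N_i$ for every $i$.
\end{theoremx}

Taking vertex groups $(\ZZ/2\ZZ)^k$ with $k$ large, we get hyperbolic right-angled Coxeter groups whose free powers have pairwise non-isomorphic von Neumann algebras.

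\subsection{Local rigidity}
All of the above is deduced from Theorem \ref{thm:local}. Its simplest case is the following.

\begin{theoremx}\label{F}
Let $M_\Gamma$ be a thick graph product. Every endomorphism of $M_\Gamma$ that is sufficiently close to the identity on the vertex algebras, in $\|\cdot\|_2$, is unitarily conjugate to one that restricts to an inner automorphism of each $A_v$.
\end{theoremx}

The scheme is Weil's \cite{We64}: a vanishing theorem for the linearized problem is iterated. The linear part uses angles between spaces of fixed vectors, in the spirit of \cite{Ga73,DJ02}. In the norm $\|\cdot\|_2$ linearization is not automatic, because a small perturbation may be concentrated under a small projection, and then quadratic terms are as large as linear ones. We control these terms with the almost orthogonality, in the sense of \cite{Po83}, of the relative commutants of the vertex algebras.

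\subsection{Paper overview}
Section \ref{sec:prelim} fixes notation and collects known results. Section \ref{sec:angles} estimates the angles between relative commutants, and Section \ref{sec:local} proves local rigidity. In Section \ref{sec:sym} we deduce Theorem \ref{D}, and we prove Theorem \ref{C} by comparing the symmetries of $M_\Gamma$ with those of its crossed products by $\ZZ/2\ZZ$. Section \ref{sec:free} combines local rigidity with the free malleable deformation and proves Theorem \ref{E}. Theorem \ref{A} is proved in Section \ref{sec:main}.

\subsection*{Comments}
Some lower bound on the size of the vertex algebras is needed (Remark \ref{rem:hexagon}); we have not tried to make the constants explicit. Theorem \ref{A} covers neither cycles nor abelian vertex algebras. For the latter, and so for Green's cyclic groups themselves, we only obtain Theorems \ref{D}, \ref{E} and \ref{F}.

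\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
The algebras that we compare are tracial and have separable predual. We write $\calU(A)$ for the unitary group of $A$ and $\calZ(A)$ for its center. Integrals over compact groups refer to the Haar probability measure. For finite-dimensional $A$, Schur orthogonality gives
\begin{equation}\label{eq:schur}
\int_{\calU(A)}|\tau(g)|^2\,dg\le\omega(A),\qquad
\int_{\calU(A)}\|E_{\calZ(A)}(g)\|_2^2\,dg=\nu(A).
\end{equation}

For a II$_1$-factor $N$ we give $\Aut(N)$ the topology of pointwise $\|\cdot\|_2$-convergence and $\Out(N)$ the quotient topology. The latter is Polish if $N$ is full \cite{Co74}. If $p\in N$ is a non-zero projection, every class in $\Out(N)$ has a representative fixing $p$. Restriction then gives an isomorphism of topological groups $\Out(N)\cong\Out(pNp)$.

\subsection{Simple graphs}
Graphs are finite and simple, and subgraphs are induced. We write $u\sim v$ if $u$ and $v$ share an edge, $\Link(v)=\{u:u\sim v\}$ and $\Star(v)=\Link(v)\cup\{v\}$. Two vertices are \emph{non-adjacent} if they are distinct and share no edge.

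If the girth is at least $5$, two distinct vertices have at most one common neighbour. Hence atomic graphs are rigid in the sense of \cite{BCC24}, and distinct vertices have distinct links. An atomic graph contains a cycle of length at least $5$. So it contains two disjoint edges, and it still contains a path with four vertices after any one vertex is removed.

\begin{example}
The complement of a star in the Petersen graph is a hexagon, which stays connected when a vertex is removed. So this graph is strongly atomic. In the incidence graph of a finite projective plane, the complement of the star of a point $c$ consists of the other points and the lines missing $c$. Any two of these lines meet, and each of these points lies on at least two of them but not on all of them. So the complement stays connected when a vertex is removed. By duality the incidence graph is strongly atomic.
\end{example}

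\subsection{Graph products}
We follow \cite{CF17}. Let $\calW_\Gamma$ be the right-angled Coxeter group of $\Gamma$ and let $M=M_\Gamma$. Then
\[
L^2(M)=\bigoplus_{\ww\in\calW_\Gamma}\mathring\calH_\ww ,
\]
where $\mathring\calH_e=\CC1$ and, for a reduced word $\ww=v_1\cdots v_n$, the space $\mathring\calH_\ww$ is spanned by the \emph{reduced operators} $a_1\cdots a_n$ with $a_i\in A_{v_i}\ominus\CC1$. For $X\subseteq\Gamma$ let $M_X$ be generated by the $A_v$, $v\in X$. We write $E_X$ for the trace-preserving conditional expectation onto $M_X$ and for the associated projection on $L^2$. We have $E_XE_Y=E_{X\cap Y}$ and $E_\varnothing=\tau(\cdot)1$. For every vertex $w$,
\begin{equation}\label{eq:afp}
M=M_{\Star(w)}*_{M_{\Link(w)}}M_{\Gamma\setminus\{w\}}.
\end{equation}
Trace-preserving automorphisms of the $A_v$ extend jointly to an automorphism of $M$.

We write $R\prec_NB$ for Popa's intertwining relation \cite{Po06}. For $R\subseteq pNp$ it means that $pL^2(\langle N,e_B\rangle)p$ contains a non-zero $R$-central vector. Equivalently, there is no sequence $x_n\in\calU(R)$ with $\|E_B(a^*x_nb)\|_2\to0$ for all $a,b\in N$.

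\begin{lemma}\label{lem:words}
Let $X,X',Y\subseteq\Gamma$.
\begin{enumerate}
\item If $R\subseteq pM_Xp$ and $R\prec_MM_Y$, then $R\prec_{M_X}M_{X\cap Y}$.
\item Suppose that $\Gamma$ has girth at least $5$ and that the $A_v$ are finite-dimensional. If $S=\Star(w)$, then $L^2(M)\ominus L^2(M_S)$ embeds in a multiple of the coarse $M_S$-bimodule.
\item Let $L^2(X,Y)$ be the closed span of $M_XM_Y$ in $L^2(M)$. Then $L^2(X,Y)\cap L^2(X',Y)=L^2(X\cap X',Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every reduced operator is a product $a_laa_r$, where $a_l\in M_X$, $a_r\in M_Y$ and the word $\uu$ of $a$ is shortest in $\calW_X\uu\calW_Y$. For two such middle parts $a$ and $b$, \cite[Proposition 5.1]{BCC24} gives
\begin{equation}\label{eq:exp}
E_Y(a^*xb)=\tau(a^*b)\,E_{X\cap Y\cap\Link(\uu)}(x),\qquad x\in M_X,
\end{equation}
where $\Link(\uu)$ is the intersection of the links of the letters of $\uu$.

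(1) By \eqref{eq:exp}, a sequence of unitaries witnessing $R\not\prec_{M_X}M_{X\cap Y}$ also witnesses $R\not\prec_MM_Y$.

(2) Take $X=Y=S$ and $\uu\ne e$. Then $\uu$ has a letter outside $S$, so $S'=S\cap\Link(\uu)$ has at most one vertex. By \eqref{eq:exp}, $a$ generates the bimodule $L^2(M_S)\otimes_{M_{S'}}L^2(M_S)$. It embeds in the coarse bimodule because $M_{S'}$ is finite-dimensional.

(3) The space $L^2(X,Y)$ is the sum of those $\mathring\calH_\ww$ for which the shortest element of $\ww\calW_Y$ lies in $\calW_X$.
\end{proof}

\subsection{Amalgamated free products}
Let $N=N_1*_BN_2$ and $\widetilde N=N*_B(B\overline\otimes\calL(\FF_2))$. The free malleable deformation of \cite{IPP08} consists of a continuous one-parameter group $(\alpha_t)$ of automorphisms of $\widetilde N$ fixing $B$ pointwise, and an automorphism $\sigma$ with $\sigma|_N=\mathrm{id}$ and $\sigma\alpha_t=\alpha_{-t}\sigma$. As an $N$-bimodule, $L^2(\widetilde N)\ominus L^2(N)$ has the form $L^2(N)\otimes_B\calK$ for some $B$-$N$-bimodule $\calK$. We use the following results of \cite{IPP08}; see also \cite[Section 2]{Io15}.

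\begin{theorem}\label{thm:ipp}
Let $R\subseteq pNp$ be a von Neumann subalgebra.
\begin{enumerate}
\item Suppose that $R\subseteq pN_1p$ and $R\not\prec_{N_1}B$. If $x\in pN$ satisfies $Rx\subseteq xN_1$, then $x\in N_1$.
\item If $\sup_{x\in\calU(R)}\|\alpha_t(x)-x\|_2<\|p\|_2$ for some $t>0$, then $R\prec_NN_1$ or $R\prec_NN_2$.
\item Suppose that $N_1$ is a II$_1$-factor, $R'\cap pNp=\CC p$, $R\prec_NN_1$ and $R\not\prec_NB$. Then there is a partial isometry $x\in N$ with $xx^*=p$ and $x^*Rx\subseteq N_1$.
\end{enumerate}
\end{theorem}

We recall how (3) follows from (1). Take a normal $*$-homomorphism $\phi:R\to\Mat_n(N_1)$ and a non-zero partial isometry $V\in p\Mat_{1,n}(N)\phi(p)$ with $rV=V\phi(r)$ for $r\in R$. By \cite[Remark 3.8]{Va08} we may assume that $\phi(R)\not\prec B$. Then $V^*V\in\Mat_n(N_1)$ by (1), and $VV^*=p$ by irreducibility. Finally, $V^*V$ is equivalent in $\Mat_n(N_1)$ to a projection in $N_1$.

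\section{Angles between relative commutants}\label{sec:angles}

In this section we show that the commutants of two large non-adjacent vertex algebras are almost orthogonal modulo their intersection. The argument is a ping-pong estimate of the kind used for free products in \cite{Av82}. Until Corollary \ref{cor:factor} the graph and the tracial vertex algebras are arbitrary.

Let $\Pi_v$ be the projection of $L^2(M)$ onto the sum of those $\mathring\calH_\ww$ for which $\ww$ has a reduced expression starting with $v$. For non-adjacent $u,v$ we have $\Pi_u\Pi_v=0$ and $\Pi_uE_{\Link(v)}=0$.

A continuous homomorphism $\lambda_v:G\to\calU(A_v)$ from a compact group is called \emph{$\kappa$-spread} if $\int|\tau(\lambda_v(g))|\,dg\le\kappa^2$. By \eqref{eq:schur}, the inclusion of $\calU(C)$ is $\omega(C)^{1/4}$-spread for every finite-dimensional $C\subseteq A_v$. On any $M$-bimodule we write
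\[
P_vx=\int\lambda_v(g)x\lambda_v(g)^*\,dg
\]
for the projection onto the $\lambda_v(G)$-central vectors.

\begin{lemma}\label{lem:pingpong}
Let $\lambda_v,\lambda_v':G\to\calU(A_v)$ be continuous homomorphisms, with $\lambda_v$ being $\kappa$-spread. If $x\in L^2(M)$ satisfies $\lambda_v(g)x=x\lambda'_v(g)$ for all $g$, then
\[
\|(1-\Pi_v)x-E_{\Link(v)}x\|_2\le\kappa\,\|x-E_{\Star(v)}x\|_2 .
\]
\end{lemma}

\begin{proof}
The space $\calH=L^2(M)\ominus L^2(M_{\Star(v)})$ is an $A_v$-bimodule. If $\ww\notin\calW_{\Star(v)}$, then $\ww$ starts with $v$ if and only if $\ww v$ does. Hence right multiplication by $A_v$ commutes with $\Pi_v$ on $\calH$. For left multiplication we have $(1-\Pi_v)a(1-\Pi_v)=\tau(a)(1-\Pi_v)$ for $a\in A_v$. Let $T$ be the projection $\xi\mapsto\int\lambda_v(g)\xi\lambda_v'(g)^*dg$ on $\calH$. It follows that
\[
\|(1-\Pi_v)T\|^2=\|(1-\Pi_v)T(1-\Pi_v)\|\le\int|\tau(\lambda_v(g))|\,dg\le\kappa^2 .
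\]
The vector $x-E_{\Star(v)}x$ is fixed by $T$, and $(1-\Pi_v)E_{\Star(v)}=E_{\Link(v)}$.
\end{proof}

\begin{proposition}\label{prop:angles}
Let $u,v$ be non-adjacent and let $\lambda_u,\lambda_v$ be $\kappa$-spread. Put $L=\Link(u)\cap\Link(v)$.
\begin{enumerate}
\item On $L^2(M)$ we have $\|P_uP_v-E_L\|\le4\kappa$ and $\|P_uE_{\{v\}}-E_\varnothing\|\le\kappa$.
\item On any multiple of the coarse $M$-bimodule we have $\|P_uP_v\|\le4\kappa$.
\item Let $\kappa<1/4$, and let $\lambda_u',\lambda_v'$ be as in Lemma \ref{lem:pingpong}. If $0\ne x\in M$ satisfies $\lambda_i(g)x=x\lambda_i'(g)$ for $i=u,v$ and all $g$, then $x\in M_L$, $\lambda_u=\lambda_u'$ and $\lambda_v=\lambda_v'$.
\item Let $A_u$ be finite-dimensional, let $\lambda_u$ be the inclusion of $\calU(A_u)$, and let $y\in\calU(A_u)$. If $x,x'\in L^2(M)$ satisfy $ax=xyay^*$ for $a\in A_u$ and $P_vx'=x'$, then
\[
|\langle x,x'\rangle|\le\big(2\kappa+\|E_{\calZ(A_u)}(y)\|_2\big)\|x\|_2\|x'\|_2 .
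\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $P_v=E_{\Link(v)}+R_v$ for a projection $R_v$, and $\|(1-\Pi_v)R_v\|\le\kappa$ by Lemma \ref{lem:pingpong}. The same holds for $u$. The relations for $\Pi_u$ and $\Pi_v$ show that $E_{\Link(u)}R_v$, $R_uE_{\Link(v)}$ and $R_uE_{\{v\}}$ have norm at most $\kappa$, and that $\|R_uR_v\|\le2\kappa$.

(2) Apply (1) to $M*\calL(\ZZ)$, a graph product with one more isolated vertex. Its $L^2$-space contains the coarse $M$-bimodule orthogonally to $L^2(M)$.

(3) Put $r=\|x-E_Lx\|_2$ and $x_i=(1-\Pi_i)x-E_{\Link(i)}x$, so that $\|x_i\|_2\le\kappa r$. Since $\Pi_vx=\Pi_vx_u$, we get
\[
\|x-E_{\Link(v)}x\|_2=\|\Pi_vx_u+x_v\|_2\le2\kappa r .
\]
The same holds for $u$. Hence $r\le4\kappa r$, and $x\in M_L$. So $x$ commutes with $A_u$ and $(\lambda_u(g)-\lambda_u'(g))x=0$. As $\|ax\|_2=\|a\|_2\|x\|_2$ for $a\in A_u$, this gives $\lambda_u=\lambda_u'$. The argument for $v$ is the same.

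(4) The vector $E_{\Star(u)}x$ lies in $\calZ(A_u)y^*\otimes L^2(M_{\Link(u)})$. Therefore $\|E_{\Link(u)}x\|_2\le\|E_{\calZ(A_u)}(y)\|_2\|x\|_2$, and Lemma \ref{lem:pingpong} gives
\[
\|(1-\Pi_u)x\|_2\le\big(\kappa+\|E_{\calZ(A_u)}(y)\|_2\big)\|x\|_2 .
\]
Moreover $\|\Pi_ux'\|_2=\|\Pi_u(1-\Pi_v)R_vx'\|_2\le\kappa\|x'\|_2$.
\end{proof}

\begin{corollary}\label{cor:factor}
Let $\Gamma$ be atomic and let the $A_v$ be finite-dimensional with $\omega(A_v)\le\kappa^4$, where $\kappa<1/5$. Then $M$ is a full II$_1$-factor and each $M_{\Link(w)}$ is a II$_1$-factor. If $X\subseteq\Gamma$ contains a path with four vertices, then $M_X$ is a II$_1$-factor with $M_X'\cap M=\CC$.
\end{corollary}

\begin{proof}
For a path $v_1,v_2,v_3,v_4$, Proposition \ref{prop:angles}(1) gives $\|P_{v_1}P_{v_3}P_{v_4}-E_\varnothing\|\le5\kappa<1$. So every bounded sequence that asymptotically commutes with $M_X$ is asymptotically scalar. The center of $M_{\Link(w)}$ lies in $A_w$ by Proposition \ref{prop:angles}(3), so it is trivial. All these algebras are infinite-dimensional.
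\end{proof}

\section{Local rigidity}\label{sec:local}

We prove local rigidity in a form that also covers the applications in Sections \ref{sec:free} and \ref{sec:main}. The following data are fixed:
\begin{itemize}
\item an atomic graph $\Gamma$ with $d$ vertices, and a graph product $M=M_\Gamma$ of finite-dimensional algebras $A_v$;
\item an atomic subgraph $\Gamma_0$, equal either to $\Gamma$ or to $\Gamma\setminus\{w\}$ for some vertex $w$;
\item a tracial von Neumann algebra $\calM\supseteq M$;
\item unital subalgebras $C_v\subseteq A_v$, with $G_v=\calU(C_v)$, for $v\in\Gamma_0$.
\end{itemize}

\begin{definition}
A \emph{representation} is a family $\pi$ of continuous homomorphisms $\pi_v:G_v\to\calU(\calM)$, $v\in\Gamma_0$, such that $\pi_u$ and $\pi_v$ have commuting ranges whenever $u\sim v$. It is \emph{standard} if $\pi_v(g)=y_vgy_v^*$ for some $y_v\in\calU(A_v)$. We put $\|\pi-\pi'\|=\sup_{v,g}\|\pi_v(g)-\pi_v'(g)\|_2$ and write $\iota$ for the family of inclusions. A pair of non-adjacent vertices of $\Gamma_0$ is \emph{regular} if it has no common neighbour in $\Gamma\setminus\Gamma_0$.

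We say that $(\mathrm O_\kappa)$ holds if $\omega(C_v)\le\kappa^4$ for all $v\in\Gamma_0$ and if, for every standard representation $\lambda$ and every regular pair $u,v$,
\[
\|P_uP_v\|\le4\kappa\quad\text{on }L^2(\calM)\ominus L^2(M).
\]
\end{definition}

\begin{theorem}\label{thm:local}
There are constants $\kappa_d\in(0,1/5)$ and $c_d>0$, depending only on $d$, with the following property. If $(\mathrm O_{\kappa_d})$ holds, there is $\delta_0>0$ such that for every representation $\pi$ with $\|\pi-\iota\|\le\delta_0$ there is a unitary $z\in\calM$ for which $z\pi z^*$ is standard and $\|z-1\|_2\le c_d\|\pi-\iota\|$.
\end{theorem}

We define $\varepsilon_d=\kappa_d^4$. Theorem \ref{F} is the case $\Gamma_0=\Gamma$, $\calM=M$, $C_v=A_v$. The theorem is obtained by iterating the next proposition.

\begin{proposition}\label{prop:step}
If $\kappa$ and $\delta$ are sufficiently small, depending only on $d$, the following holds. Assume $(\mathrm O_\kappa)$, let $\lambda$ be standard, and let $\pi$ be a representation with $\|\pi-\lambda\|\le\delta$. Then there is a unitary $z\in\calM$ with $\|z-1\|_2=O(\delta)$ such that $z\pi_v(g)z^*$ is within $\delta/4$ of $A_v$ in $\|\cdot\|_2$, for all $v\in\Gamma_0$ and $g\in G_v$.
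\end{proposition}

The constants in $O(\cdot)$ depend only on $d$. By $o(\delta^k)$ we mean a quantity bounded by $\delta^k$ times a function of $(d,\kappa,\delta)$ that tends to $0$ as $\kappa,\delta\to0$. We write $x\approx y$ if $\|x-y\|_2=o(\delta)$. An element $x\in\calM$ is \emph{small} if $\|x\|=O(1)$ and $\|x\|_2=O(\delta)$. Vertices belong to $\Gamma_0$, and links and stars are taken in $\Gamma_0$, unless stated otherwise.

We use the following observation twice. If $x,x'$ are small and $Q,Q'$ are orthogonal projections on $L^2(\calM)$, then
\begin{equation}\label{eq:hilbert}
Qx'\approx x\ \text{ and }\ Q'x\approx x'\quad\Longrightarrow\quad x\approx x'.
\end{equation}
Indeed $Qx\approx x$, so $\|x\|_2^2=\langle x,Qx'\rangle+o(\delta^2)=\langle x,x'\rangle+o(\delta^2)$, and the same holds for $x'$.

\subsection{Twisted averages}
For $g\in G_v$ put $\rho(g)x=\lambda_v(g)x\pi_v(g)^*$, and let $Q_v=\int_{G_v}\rho(g)\,dg$. This is an orthogonal projection on $L^2(\calM)$ and a contraction for the operator norm. The actions of $G_u$ and $G_v$ commute if $u\sim v$. For a list $\ww=(v_1,\dots,v_r)$ of at most six vertices we put
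\[
P_\ww=P_{v_1}\cdots P_{v_r},\qquad Q_\ww=Q_{v_1}\cdots Q_{v_r},\qquad[\ww]=Q_\ww1 .
\]
Then $[\ww]-1$ is small. Moreover
\begin{equation}\label{eq:trace}
\tau([\ww])=1+O(\delta^2),
\end{equation}
because $\tau([\ww])-1$ is a telescoping sum of terms $\langle(Q_v-1)[\ww'],(1-Q_v)1\rangle$.

A triple $(u,v,k)$ is \emph{admissible} if $u,v$ are non-adjacent and $k\notin\Star_\Gamma(c)$ whenever $c\in\Gamma$ is a common neighbour of $u$ and $v$.

\begin{lemma}\label{lem:tail}
Let $\ww$ be an admissible triple or the reverse of one. Then $[\ww\ww']\approx[\ww]$ for every list $\ww'$ of at most three vertices.
\end{lemma}

\begin{proof}
We first show that $\|P_\ww-E_\varnothing\|\le5\kappa$ on $L^2(\calM)$. By taking adjoints we may assume that $\ww=(u,v,k)$ is admissible. On $L^2(M)$ the estimate follows from Proposition \ref{prop:angles}(1). On the complement it follows from $(\mathrm O_\kappa)$ if $u,v$ is regular. Otherwise $u,v\in\Link_\Gamma(w)$ and $k\notin\Star_\Gamma(w)$. If $k\not\sim v$, then $v,k$ is a regular pair. If $k\sim v$, then $P_\ww=P_uP_kP_v$, and $u,k$ is a regular pair since $\Gamma$ has no squares. This proves the estimate.

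Now let $\zeta$ be small and put $y=Q_\ww\zeta-P_\ww\zeta$, which is small too. For $g\in G_{v_1}\times G_{v_2}\times G_{v_3}$ let $a_g$ and $b_g$ be the products of the images of the coordinates of $g$ under $\lambda$ and $\pi$ respectively. Then $\|a_g-b_g\|_2\le3\delta$ and $y=\int a_g\zeta(b_g-a_g)^*dg$. By Cauchy--Schwarz,
\[
\|y\|_2^2=\int\tau\big(y^*a_g\zeta(b_g-a_g)^*\big)dg\le3\delta\Big(\int\|y^*a_g\zeta\|_2^2\,dg\Big)^{1/2}.
\]
The last integral equals
\[
\tau\big(yy^*P_\ww(\zeta\zeta^*)\big)\le\|y\|_2^2\|\zeta\|_2^2+5\kappa\|yy^*\|_2\|\zeta\zeta^*\|_2=O(\delta^4+\kappa\delta^2).
\]
Hence $y\approx0$, and so $Q_\ww\zeta\approx P_\ww\zeta\approx\tau(\zeta)1$. Take $\zeta=[\ww']-1$ and use \eqref{eq:trace}.
\end{proof}

\begin{lemma}\label{lem:f}
For each $u$ choose an admissible triple starting with $u$, and let $f_u=Q_uf_u$ be the corresponding element $[u,\cdot,\cdot]$.
\begin{enumerate}
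\item For every admissible triple we have $[u,v,k]\approx f_u$.
\item If $u\ne v$ have a common neighbour in $\Gamma_0$, then $Q_uf_v\approx f_u$.
\item If $u\sim v$, then $Q_uf_v\approx Q_vf_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix non-adjacent $u,v$. The vertices $k$ for which $(u,v,k)$ is admissible form one of the sets $\Gamma_0$, $\Gamma_0\setminus\Star(c)$ or $\Gamma\setminus\Star_\Gamma(w)$. Each is non-empty and connected. If $k\sim k'$ both lie in this set, Lemma \ref{lem:tail} gives
\[
[u,v,k]\approx[u,v,k,k']=[u,v,k',k]\approx[u,v,k'].
\]
So $[u,v,k]$ does not depend on $k$, up to $\approx$. If $v\sim v'$ lie outside $\Star(u)$, then $(u,v,v')$ and $(u,v',v)$ are admissible because there are no triangles, and $[u,v,v']=[u,v',v]$. Since $\Gamma_0\setminus\Star(u)$ is connected, there is no dependence on $v$ either.

(2) Let $c$ be the common neighbour and pick $k\in\Link(u)\setminus\{c\}$. By the girth condition $(u,v,k)$ is admissible and $k\notin\Star(v)$. So $f_v\approx[v,k,l]$ for some $l$, and $Q_uf_v\approx[u,v,k,l]\approx[u,v,k]\approx f_u$.

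(3) Pick $k\in\Link(v)\setminus\{u\}$ and $l\in\Link(k)\setminus\{v\}$. By the girth condition $(u,k,l)$ and $(l,v,u)$ are admissible. Hence
\[
Q_vf_u\approx[v,u,k,l]=[u,v,l,k]\approx[u,v,l].
\]
Also $f_v\approx[v,l,k']$ for some $k'$, so $Q_uf_v\approx[u,v,l,k']\approx[u,v,l]$.
\end{proof}

A small element $\eta$ is said to be \emph{of type $c$} if $Q_u\eta\approx\eta$ for all $u\in\Link(c)$. In that case $\rho(g)\eta\approx\eta$ for all $g\in G_u$ and $u\in\Link(c)$.

\begin{lemma}\label{lem:xi}
There is $\xi\in\calM$ such that $\xi-1$ is small, $\tau(\xi)=1+O(\delta^2)$, and $\xi-f_c$ is of type $c$ for every $c$.
\end{lemma}

\begin{proof}
For $u\sim c$ put $\xi_{c,u}=f_c+(1-Q_c)f_u$. Lemma \ref{lem:f}(3) gives $\xi_{c,u}\approx\xi_{u,c}$. If $v\ne u$ is another neighbour of $c$, then Lemma \ref{lem:f}(2) gives $Q_u(1-Q_c)f_v\approx(1-Q_c)f_u$, and the same with $u$ and $v$ exchanged. So $\xi_{c,u}\approx\xi_{c,v}$ by \eqref{eq:hilbert}. As $\Gamma_0$ is connected, all $\xi_{c,u}$ agree up to $\approx$. Let $\xi$ be one of them. Then $\xi-f_c\approx(1-Q_c)f_u$, and the right side is fixed by $Q_u$. The trace is given by \eqref{eq:trace}.
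\end{proof}

\subsection{The quadratic terms}
If $u\ne v$ lie in $\Link(c)$, then $u,v$ is a regular pair. So Proposition \ref{prop:angles}(1) and $(\mathrm O_\kappa)$ give
\begin{equation}\label{eq:gap}
P_uP_vx\approx E_{\{c\}}x\qquad\text{for small }x .
\end{equation}
We write $x\lesssim A_c$ if $x\approx E_{\{c\}}x$.

\begin{lemma}\label{lem:quad}
Let $\eta$ be of type $c$.
\begin{enumerate}
\item We have $\eta\eta^*\lesssim A_c$.
\item If $\eta'$ is of type $c'\ne c$, then $\eta^*\eta'\approx0$.
\item We have $\eta\xi^*\lesssim A_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix distinct $u,v\in\Link(c)$. For all $x,y$ we have
\[
P_u(xy^*)=\int_{G_u}(\rho(g)x)(\rho(g)y)^*\,dg .
\]
Hence $P_u(\eta y^*)\approx\eta(Q_uy)^*$ whenever $\|y\|=O(1)$, and likewise for $v$.

(1) Taking $y=\eta$ shows that $\eta\eta^*\approx P_uP_v(\eta\eta^*)$. Now apply \eqref{eq:gap}.

(2) By (1) and the orthogonality of $A_c\ominus\CC$ and $A_{c'}\ominus\CC$,
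\[
\|\eta^*\eta'\|_2^2=\tau(\eta\eta^*\eta'\eta'^*)=\|\eta\|_2^2\|\eta'\|_2^2+o(\delta^2)=o(\delta^2).
\]

(3) Put $x_u=\eta f_u^*$ and $x_v=\eta f_v^*$. By Lemma \ref{lem:f}(2) we have $P_ux_v\approx x_u$ and $P_vx_u\approx x_v$. So $x_u\approx x_v$ by \eqref{eq:hilbert}. Therefore $x_u\approx P_uP_vx_u$, and $x_u\lesssim A_c$ by \eqref{eq:gap}.

Put $\zeta_u=\xi-f_u$ and $\zeta_v=\xi-f_v$. The relation $x_u\approx x_v$ says that $\eta\zeta_u^*\approx\eta\zeta_v^*$. By (2) and Lemma \ref{lem:xi} we have $\zeta_u^*\zeta_v\approx0$. Hence
\[
\|\eta\zeta_u^*\|_2^2=\tau(\eta^*\eta\,\zeta_u^*\zeta_v)+o(\delta^2)=o(\delta^2).
\]
So $\eta\xi^*=x_u+\eta\zeta_u^*\approx x_u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
For $g\in G_c$ the element $\eta_g=\rho(g)\xi-\xi=(\rho(g)-1)(\xi-f_c)$ is of type $c$. Put $h=\xi\xi^*$, so that $h-1$ is small. By Lemma \ref{lem:quad},
\[
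\lambda_c(g)h\lambda_c(g)^*-h=\eta_g\xi^*+\xi\eta_g^*+\eta_g\eta_g^*\lesssim A_c .
\]
Hence $h_c=h-P_ch$ is small, has trace zero, and satisfies $h_c\lesssim A_c$.

Let $u\sim c$ and pick $v\in\Link(c)\setminus\{u\}$. Proposition \ref{prop:angles}(1) gives $P_uh_v\approx0$. Applying \eqref{eq:gap} to $h-1$, we find
\[
E_{\{c\}}h\approx P_uP_vh=h-h_u-P_uh_v\approx h-h_u .
\]
Thus $h\approx E_{\{u,c\}}h$ for every edge $\{u,c\}$. Two disjoint edges now give $h\approx\tau(h)1$. Since $\tau(h)=2\operatorname{Re}\tau(\xi)-1+\|\xi-1\|_2^2=1+O(\delta^2)$, we obtain $\xi\xi^*\approx1$.

Write $\xi=h^{1/2}z$ with $z$ unitary. Then $\|\xi-z\|_2\le\|h-1\|_2$, so $z\approx\xi$ and $\|z-1\|_2=O(\delta)$. Finally
\[
\lambda_c(g)z\pi_c(g)^*z^*-1\approx\eta_g\xi^*\lesssim A_c .
\]
So $z\pi_c(g)z^*$ is within $o(\delta)$ of $A_c$. This is at most $\delta/4$ once $\kappa$ and $\delta$ are small.
\end{proof}

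\subsection{Iteration}
The remaining step is the usual correction of an approximate representation by averaging, compare \cite{Ka82}.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\kappa_d<1/5$ be small enough for Proposition \ref{prop:step}. Let $\lambda,\pi,\delta,z$ be as in that proposition and put $\pi'=z\pi z^*$. We claim that, for $\delta$ below a bound depending on the $A_v$, there is a standard $\lambda'$ with $\|\pi'-\lambda'\|\le\delta/2$.

We write $O_A(\cdot)$ for operator norm estimates in $A_v$ whose constants may depend on $A_v$; all norms on $A_v$ are equivalent. Put $\phi(g)=E_{\{v\}}(\pi_v'(g))$. Then $\phi(g^{-1})=\phi(g)^*$ and
\[
\phi(gg')-\phi(g)\phi(g')=E_{\{v\}}\big((\pi_v'(g)-\phi(g))(\pi_v'(g')-\phi(g'))\big)=O_A(\delta^2).
\]
Write $\phi(g)=(1+b(g))\lambda_v(g)$, so that $b(g)=O_A(\delta)$. Then $b(g)+b(g)^*=O_A(\delta^2)$ and
\[
b(gg')=b(g)+\lambda_v(g)b(g')\lambda_v(g)^*+O_A(\delta^2).
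\]
Integrating over $g'$ gives $b(g)=\bar b-\lambda_v(g)\bar b\lambda_v(g)^*+O_A(\delta^2)$, where $\bar b=\int b$. The unitary $y=\exp((\bar b-\bar b^*)/2)$ therefore satisfies $y\lambda_v(g)y^*=\phi(g)+O_A(\delta^2)$. Put $\lambda'_v=y\lambda_vy^*$. Then $\|\pi'-\lambda'\|\le\delta/4+O_A(\delta^2)$, which proves the claim.

Start with $\lambda=\iota$ and $\delta=\|\pi-\iota\|$, and iterate. The $n$-th unitary is within $O(2^{-n}\delta)$ of $1$, so the products of these unitaries converge in $\|\cdot\|_2$ to a unitary $z$ with $\|z-1\|_2=O(\delta)$. The standard representations form a compact set, so $z\pi z^*$ is standard.
\end{proof}

\section{Symmetry groups and the graph}\label{sec:sym}

In this section $M=M_\Gamma$ is a thick graph product. We put $K_v=\Inn(A_v)$ and let $K=\prod_vK_v$ act on $M$ vertex by vertex.

\subsection{The outer automorphism group}

\begin{theorem}\label{thm:lie}
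The map $K\to\Out(M)$ is an isomorphism onto an open subgroup of countable index, which is the identity component. The fundamental group of $M$ is countable.
\end{theorem}

\begin{proof}
The map is continuous. It is injective by Proposition \ref{prop:angles}(3), and its image is open by Theorem \ref{F}. The group $K$ is compact and connected, and $\Out(M)$ is Polish by Corollary \ref{cor:factor}. This proves the first statement.

For the second we use the separability argument of \cite{Co80}. Fix increasing projections $p_t\in M$ with $\tau(p_t)=t$. If the fundamental group is uncountable, there are isomorphisms $\theta_t:M\to p_tMp_t$ for uncountably many $t\in[1/2,1]$. By separability we find $t<t'$ such that $\theta_t$ and $\theta_{t'}$ are as close as we wish on all $\calU(A_v)$. Then $\theta=\theta_{t'}^{-1}\theta_t$ is a non-unital endomorphism, and $\pi_v(g)=\theta(g)+1-\theta(1)$ defines a representation close to $\iota$. By Theorem \ref{thm:local} it is conjugate to a standard one, so $\pi_v(-1)=-1$. This forces $\theta(1)=1$, a contradiction.
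\end{proof}

\begin{remark}\label{rem:hexagon}
Thickness cannot be dropped. Let $\Gamma$ be the hexagon with vertices $1,\dots,6$ and let $A_v=\calL(\ZZ/2\ZZ)$. Then $M=M_{\{1,2,3,4\}}*_{M_{\{1,4\}}}M_{\{4,5,6,1\}}$, and $M_{\{1,4\}}$ has diffuse center. Conjugating the first half by a unitary from this center, and fixing the second half, defines an automorphism. Both halves come from non-elementary subgroups of a reflection group of the hyperbolic plane, so they have trivial relative commutant. The automorphism is therefore outer unless the unitary is scalar, and $\Out(M)$ is uncountable.
\end{remark}

\subsection{Recovering the graph}
By a \emph{block} $s$ we mean a matrix summand of size $n_s\ge2$ of some vertex algebra; its vertex is denoted $v(s)$. Then $K=\prod_sK_s$ with $K_s\cong PU(n_s)$, and the $K_s$ are the minimal non-trivial closed normal subgroups of $K$. So $\Out(M)$ determines the blocks. To detect the edges we pass to a crossed product.

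Let $s\ne t$ be blocks and let $\gamma\in K_s$ have order two. Let $\widehat M=M\rtimes_\gamma\ZZ/2\ZZ$, with canonical self-adjoint unitary $U$ and spectral projections $e_\pm=(1\pm U)/2$. Since $\gamma$ is outer, $M'\cap\widehat M=\CC$. Each element of $K_t$ extends to an automorphism of $\widehat M$ fixing $U$. Let $\widehat K_t\subseteq\Out(\widehat M)$ be the group of classes of these extensions.

\begin{lemma}\label{lem:edge}
The identity component of $\Out(\widehat M)$ normalizes $\widehat K_t$ if and only if $v(s)\sim v(t)$.
\end{lemma}

\begin{proof}
Put $v=v(s)$ and $k=v(t)$. For every vertex $u$ let $C_u=A_u^\gamma$. Then $C_u=A_u$ for $u\ne v$, and $\omega(C_v)=\omega(A_v)$. The commutant of $U$ in $\widehat M$ is $M^\gamma e_+\oplus M^\gamma e_-$.

\emph{Suppose that $k\notin\Link(v)$.} By \eqref{eq:afp}, $\widehat M$ is the free product of $M_{\Star(k)}\vee\{U\}$ and $M_{\Gamma\setminus\{k\}}\vee\{U\}$ amalgamated over $M_{\Link(k)}\vee\{U\}$. Let $y_\pm\in\calU(A_k)$ be equal to $1$ outside the block $t$. Then $y_+e_++y_-e_-$ is a unitary commuting with the amalgam. Conjugating the first factor by it, and fixing the second, defines a continuous homomorphism $K_t\times K_t\to\Out(\widehat M)$. Its diagonal has image $\widehat K_t$.

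This homomorphism is injective. Indeed, a unitary implementing one of these automorphisms commutes with $U$, so it equals $x_+e_++x_-e_-$. Here $x_\pm$ commutes with $C_u$ for $u\ne k$ and implements $\Ad y_\pm$ on $C_k$. Proposition \ref{prop:angles}(3) shows that $\Ad y_\pm$ is trivial. As $K_t\times K_t$ is connected and its diagonal is not normal, $\widehat K_t$ is not normalized by the identity component.

\emph{Suppose that $k\in\Link(v)$.} It suffices to show that every $\beta\in\Aut(\widehat M)$ close to the identity normalizes $\widehat K_t$. We may compose $\beta$ with inner automorphisms. Since $\beta(e_+)$ is close to $e_+$ and has the same trace, a perturbation by a unitary close to $1$ gives $\beta(U)=U$. Then $\beta(xe_\pm)=\beta_\pm(x)e_\pm$ for automorphisms $\beta_\pm$ of $M^\gamma$ close to the identity.

By Theorem \ref{thm:local} there are unitaries $z_\pm\in M$ close to $1$ such that $\Ad z_\pm\circ\beta_\pm$ is standard on the groups $\calU(C_u)$. Applying $\gamma$, we see that $\gamma(z_\pm)z_\pm^*$ intertwines two standard representations. By Proposition \ref{prop:angles}(3) it lies in every $A_c$, so it is a scalar. As $\tau(z_\pm)\neq0$, it equals $1$, and $z_\pm\in M^\gamma$. After a perturbation by $z_+e_++z_-e_-$ we may therefore assume that $\beta_\pm(C_v)\subseteq A_v$ and $\beta_\pm|_{A_u}\in K_u$ for $u\ne v$.

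Take $0\ne b\in A_v$ with $\gamma(b)=-b$. Then $\beta(b)$ anticommutes with $U$, so $\beta(b)=b_+e_++b_-e_-$ with $b_\pm\in M$ and $\gamma(b_\pm)=-b_\pm$. For $u\in\Link(v)$ and $a\in A_u$, the element $\beta(b)$ commutes with $\beta(a)$. This means that
\[
\beta_\mp(a)b_\pm=b_\pm\beta_\pm(a).
\]
By Proposition \ref{prop:angles}(3) we get $b_\pm\in A_v$, and $\beta_+=\beta_-$ on $A_u$ for all $u\in\Link(v)$. Hence $\beta$ preserves each finite-dimensional algebra $A_u\vee\{U\}$, and it acts on $A_k$ by an element of $K_k$. So $\beta$ normalizes $\widehat K_t$.
\end{proof}

\begin{theorem}\label{thm:graph}
Let $M=M_\Gamma$ and $N=N_\Lambda$ be thick graph products of non-abelian algebras $A_v$ and $B_w$, and suppose that $M=pNp$. Then there is a graph isomorphism $\alpha:\Gamma\to\Lambda$ such that $\Out(N)\cong\Out(M)$ carries $\Inn(B_{\alpha(v)})$ onto $\Inn(A_v)$ for every $v$. In particular, $A_v$ and $B_{\alpha(v)}$ have the same blocks of size at least two.
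\end{theorem}

\begin{proof}
By Theorem \ref{thm:lie} there is a bijection $s\mapsto s'$ between the blocks of $M$ and those of $N$ such that $K_s$ corresponds to $K_{s'}$. In particular $n_s=n_{s'}$.

Let $s\ne t$ and take $\gamma'\in K_{s'}$ of order two. Its fixed points contain a II$_1$-factor by Corollary \ref{cor:factor}, so after a unitary conjugation we may assume that $\gamma'(p)=p$. Then $\gamma'|_M=\Ad y\circ\gamma$, where $\gamma\in K_s$ has order two. The unitary $y\gamma(y)$ is a scalar, and we rescale $y$ to make it $1$. This identifies $p\widehat Np$ with $\widehat M$, compatibly with $pNp=M$.

An automorphism of $\widehat M$ that is the identity on $M$ sends $U$ to $\pm U$. Consider the classes of all automorphisms of $\widehat M$ that preserve $M$ and whose restriction to $M$ has class in $K_t$. They form a group whose commutator subgroup is $\widehat K_t$, since $K_t$ is perfect. This description passes to corners, so $\Out(\widehat N)\cong\Out(\widehat M)$ carries $\widehat K_{t'}$ onto $\widehat K_t$. By Lemma \ref{lem:edge}, $v(s)\sim v(t)$ if and only if $v(s')\sim v(t')$.

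Every vertex carries a block, and distinct vertices have distinct links. So two blocks lie at the same vertex exactly when they are adjacent to the same blocks. Hence $s\mapsto s'$ induces the required graph isomorphism.
\end{proof}

Of two stably isomorphic II$_1$-factors, one is a corner of the other. So Theorem \ref{C} follows.

\section{Unique free product decomposition}\label{sec:free}

We now apply local rigidity to the free malleable deformation. The passage from $t$ to $2t$ below is Popa's reflection argument \cite{Po06}.

\begin{proposition}\label{prop:elliptic}
Let $N=N_1*_BN_2$, let $p\in B$ be a projection, and let $\Gamma_0\subseteq\Gamma$ be as in Section \ref{sec:local}. Suppose that $M_\Gamma\subseteq pNp$ and that $(\mathrm O_{\kappa_d})$ holds with $\calM=p\widetilde Np$ and $C_v=A_v$. Then $M_{\Gamma_0}\prec_NN_1$ or $M_{\Gamma_0}\prec_NN_2$.
\end{proposition}

\begin{proof}
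For small $t>0$, the restrictions of $\alpha_t$ to the groups $\calU(A_v)$ form a representation close to $\iota$. Theorem \ref{thm:local} gives a unitary $z\in p\widetilde Np$ with $z\alpha_t(M_{\Gamma_0})z^*\subseteq N$, and $z$ is as close to $p$ as we wish. Applying $\sigma$, we get $z\alpha_t(x)z^*=\sigma(z)\alpha_{-t}(x)\sigma(z)^*$ for $x\in M_{\Gamma_0}$. Hence
\[
\|\alpha_{2t}(x)-x\|_2=\|\alpha_t(x)-\alpha_{-t}(x)\|_2\le4\|z-p\|_2\qquad(x\in\calU(M_{\Gamma_0})).
\]
Now apply Theorem \ref{thm:ipp}(2).
\end{proof}

\begin{theorem}\label{thm:kurosh}
Let $M_1,\dots,M_m$ and $N_1,\dots,N_n$ be thick graph products, and suppose that $M_1*\dots*M_m=N_1*\dots*N_n$. Then $m=n$ and, after a permutation, $M_i$ is unitarily conjugate to $N_i$.
\end{theorem}

\begin{proof}
Denote the free product by $F$, and let $M$ be a unitary conjugate of some $M_i$. Then $F*\calL(\FF_2)$ is the free product of $M$ with another algebra, which we regard as an isolated vertex. By Proposition \ref{prop:angles}(1), condition $(\mathrm O_{\kappa_d})$ holds for $\Gamma_0=\Gamma$ and for every $\calM$ between $M$ and $F*\calL(\FF_2)$. Also $M'\cap F=\CC$.

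Suppose that $M\subseteq N_j*(N_{j+1}*\dots*N_n)$. Proposition \ref{prop:elliptic} and Theorem \ref{thm:ipp}(3) conjugate $M$ into $N_j$ or into $N_{j+1}*\dots*N_n$. By induction each $M_i$ is conjugate into some $N_j$. By symmetry $N_j$ is conjugate into some $M_{i'}$. So $M_i\subseteq yN_jy^*\subseteq zM_{i'}z^*$ for unitaries $y,z$. Lemma \ref{lem:words}(1), applied to the free product of the $M_i$, gives $i=i'$. Then $z\in M_i$ by Theorem \ref{thm:ipp}(1), so $M_i=yN_jy^*$. Distinct free factors are not conjugate, again by Lemma \ref{lem:words}(1). Hence $i\mapsto j$ is injective, and by symmetry it is bijective.
\end{proof}

\section{Graph product rigidity}\label{sec:main}

This section proves Theorem \ref{A}. Let $M$ and $N$ be thick graph products of non-abelian algebras $A_v$ and $B_v$, with $M=pNp$. By Theorem \ref{thm:graph} we may assume that they are defined over the same graph $\Gamma$, and that $\Inn(B_v)$ corresponds to $\Inn(A_v)$ for each $v$. We write $\tau$ for the trace of $N$. The projections $P_v$ refer to the inclusions of $\calU(A_v)$.

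\subsection{Key estimate for induced bimodules}
We want to apply Proposition \ref{prop:elliptic} to the splittings \eqref{eq:afp} of $N$. For this we need to bound the angles of Section \ref{sec:angles} in bimodules induced from a star of $N$, about whose position relative to $M$ we so far know very little. We start with a standard inequality.

\begin{lemma}\label{lem:fidelity}
Let $(\calT,\Tr)$ be a semifinite von Neumann algebra acting normally on a Hilbert space. Let $\xi,\eta$ be vectors of norm at most one whose vector functionals have densities $X^2,Y^2$, with $X,Y\in L^2(\calT)_+$. Then $|\langle\xi,\eta\rangle|^2\le\Tr(XY)$.
\end{lemma}

\begin{proof}
There are $\calT$-modular partial isometries $V,W$ on $L^2(\calT)$, with values in the given Hilbert space, such that $VX=\xi$ and $WY=\eta$. The contraction $W^*V$ is right multiplication by an element of $\calT$. So by H\"older's inequality
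\[
|\langle\xi,\eta\rangle|\le\|YX\|_1\le\|Y^{1/2}\|_4\,\|Y^{1/2}X^{1/2}\|_2\,\|X^{1/2}\|_4\le\Tr(XY)^{1/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:key}
Put $\nu=\max_v\nu(A_v)$. Let $S=\Star(w)$, and let $u,v$ be non-adjacent vertices with $u\notin S$. For every $N_S$-$N$-bimodule $\calK$ we have
\[
\|P_uP_v\|\le7\nu^{1/64}\qquad\text{on }\ p\big(L^2(N)\otimes_{N_S}\calK\big)p .
\]
\end{proposition}

\begin{proof}
After a unitary conjugation we may assume that $p$ lies in the II$_1$-factor $N_{\Link(w)}$. Put $\kappa=\nu^{1/8}$, so that the inclusions of the $\calU(A_v)$ are $\kappa$-spread. Let $e=e_{N_S}$ and $\calT=\langle N,e\rangle$, with its canonical trace $\Tr$. Let $\EE:L^1(\calT)\to L^1(N)$ be given by $\tau(x\EE(T))=\Tr(xT)$, so that $\EE(aeb)=ab$. The algebra $\calT$ acts on $L^2(N)\otimes_{N_S}\calK$ and commutes with the right action of $N$.

If $u$ and $v$ have a common neighbour $c$, then $P_u$ and $P_v$ commute with left multiplication by $A_c$; in this case let $q$ be any minimal projection of $A_c$. Otherwise put $q=p$. It suffices to bound $|\langle\xi,\eta\rangle|$ for unit vectors with $\xi=q\xi=P_u\xi$ and $\eta=q\eta=P_v\eta$.

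\smallskip
\emph{Step 1: truncation.} Let $h,h'\in L^1(qMq)_+$ be the $\tau$-densities of the vector functionals of $\xi,\eta$ on $M$. They commute with $A_u$ and $A_v$ respectively. Put $D=\kappa^{-1/2}$. Let $r,r'$ be the spectral projections of $h,h'$ for the interval $(D/\tau(q),\infty)$, so that $\tau(r),\tau(r')\le\tau(q)/D$. On $qL^2(M)q$ the operator $E_{\Link(u)\cap\Link(v)}$ is the projection onto $\CC q$. So Lemma \ref{lem:fidelity} and Proposition \ref{prop:angles}(1) give
\[
|\langle r\xi,\eta\rangle|^2\le\tau(rh^{1/2}h'^{1/2})\le4\kappa+\frac{\tau(rh^{1/2})\,\tau(h'^{1/2})}{\tau(q)}\le4\kappa+D^{-1/2}\le5\kappa^{1/4}.
\]
The same bound holds for $|\langle(1-r)\xi,r'\eta\rangle|^2$. At a cost of $2\sqrt5\,\kappa^{1/8}$ we replace $\xi,\eta$ by $(1-r)\xi,(1-r')\eta$. These are still central for $A_u$ and $A_v$ respectively and have norm at most one. The new densities $h,h'$ are bounded and satisfy
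\begin{equation}\label{eq:flat}
\|h\|_2\|h'\|_2\le D/\tau(q).
\end{equation}

\smallskip
\emph{Step 2: the tensor square.} Let $X^2,Y^2$ be the densities of $\xi,\eta$ on $\calT$, with $X,Y\in L^2(q\calT q)_+$. Then $X$ commutes with $A_u$, $Y$ commutes with $A_v$, and $\EE(X^2)=h$, $\EE(Y^2)=h'$. In particular $X$ and $Y$ are left and right bounded vectors of the $N$-bimodule $L^2(\calT)$. In $L^2(\calT)\otimes_NL^2(\calT)$ we have $\|X\otimes X\|=\|h\|_2$, $\|Y\otimes Y\|=\|h'\|_2$ and
\begin{equation}\label{eq:square}
\langle X\otimes X,Y\otimes Y\rangle=\|\EE(XY)\|_2^2\ge\Tr(XY)^2/\tau(q).
\end{equation}
Splitting the middle factor, we obtain
\[
L^2(\calT)\otimes_NL^2(\calT)=L^2(N)\otimes_{N_S}L^2(N)\otimes_{N_S}L^2(N)=L^2(\calT)\oplus\mathcal G .
\]
By Lemma \ref{lem:words}(2), $\mathcal G$ embeds in a multiple of the coarse $N$-bimodule. Hence $p\mathcal Gp$ embeds in a multiple of the coarse $M$-bimodule. The first summand is spanned by the vectors $ae\otimes eb$, and $\langle X\otimes X,ae\otimes eb\rangle=\Tr(X^2b^*ea^*)$. So the component of $X\otimes X$ in it is $X^2$, and that of $Y\otimes Y$ is $Y^2$. The vectors $X\otimes X$ and $Y\otimes Y$ are central for $A_u$ and $A_v$ respectively. Proposition \ref{prop:angles}(2) therefore gives
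\begin{equation}\label{eq:off}
\langle X\otimes X,Y\otimes Y\rangle\le\Tr(X^2Y^2)+4\kappa\|h\|_2\|h'\|_2 .
\end{equation}

\smallskip
\emph{Step 3: the diagonal term.} Choose $m_i$ with $\sum_im_iem_i^*=1$ and define $a_i$ by $Xm_ie=a_ie$. Then $X^2=\sum_ia_iea_i^*$ and $\sum_ia_ia_i^*=h$, so $a_i\in qN$. Write $Y^2=\sum_jb_jeb_j^*$ in the same way.

Let $H=\Inn(B_u)$. Since $u\notin S$, this group fixes $N_S$ pointwise, and in particular it fixes $p$. For $\gamma\in H$ put
\[
k_\gamma=\sum_ia_i\gamma(a_i)^*,\qquad k_\gamma'=\sum_jb_j\gamma(b_j)^* .
\]
These are elements of $M$. By Cauchy--Schwarz for the matrix $(a_i^*a_{i'})$ we have $\|k_\gamma\|_2\le\|h\|_2$, and likewise $\|k_\gamma'\|_2\le\|h'\|_2$. Since $N_S\subseteq N^H$,
\begin{equation}\label{eq:diag}
\Tr(X^2Y^2)=\sum_{i,j}\|E_{N_S}(b_j^*a_i)\|_2^2\le\sum_{i,j}\|E_{N^H}(b_j^*a_i)\|_2^2=\int_H\langle k_\gamma,k_\gamma'\rangle\,d\gamma .
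\end{equation}
The sum and the integral may be exchanged because $\sum_{i,j}\|b_j^*a_i\|_2^2=\tau(hh')<\infty$.

The unitary $V_\gamma$ implementing $\gamma$ on $L^2(N)$ lies in $\calT$, and $k_\gamma=\EE(X^2V_\gamma^*)$. Hence $ak_\gamma=k_\gamma\gamma(a)$ for $a\in A_u$. Similarly $ak_\gamma'=k_\gamma'\gamma(a)$ for $a\in A_v$. By Theorem \ref{thm:graph} we have $\gamma|_M=\Ad x\circ\gamma_0$ with $x\in\calU(M)$ and $\gamma_0\in\Inn(A_u)$, and $\gamma\mapsto\gamma_0$ is an isomorphism of compact groups. Write $\gamma_0=\Ad y$ on $A_u$. Then $k_\gamma x$ and $k_\gamma'x$ satisfy the hypotheses of Proposition \ref{prop:angles}(4), so
\[
|\langle k_\gamma,k_\gamma'\rangle|\le\big(2\kappa+\|E_{\calZ(A_u)}(y)\|_2\big)\|h\|_2\|h'\|_2 .
\]
By \eqref{eq:schur} the average of $\|E_{\calZ(A_u)}(y)\|_2$ is at most $\nu^{1/2}\le\kappa$. So \eqref{eq:diag} gives $\Tr(X^2Y^2)\le3\kappa\|h\|_2\|h'\|_2$.

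Together with \eqref{eq:flat}, \eqref{eq:square} and \eqref{eq:off}, this yields $\Tr(XY)^2\le7\kappa D=7\kappa^{1/2}$. By Lemma \ref{lem:fidelity} the truncated vectors satisfy $|\langle\xi,\eta\rangle|\le7^{1/4}\kappa^{1/8}$. Adding the cost of Step 1 gives the bound $7\kappa^{1/8}=7\nu^{1/64}$.
\end{proof}

We now fix $\varepsilon_d'>0$ such that $\varepsilon_d'\le\varepsilon_d^2$ and $7(\varepsilon_d')^{1/64}\le4\kappa_d$. Very thick graph products are then thick, and their vertex algebras are non-abelian.

\subsection{Unique graph product decomposition}
Assume from now on that $M$ is very thick and that $\Gamma$ is strongly atomic. We write $\widehat w=\Gamma\setminus\{w\}$.

\begin{lemma}\label{lem:half}
Let $w\in\Gamma$.
\begin{enumerate}
\item If $X\subseteq\Gamma$ contains a path with four vertices, then $M_X\not\prec_NN_{\Star(w)}$.
\item There is a partial isometry $x_w\in N$ with $x_wx_w^*=p$ and $x_w^*M_{\widehat w}\,x_w\subseteq N_{\widehat w}$.
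\end{enumerate}
\end{lemma}

\begin{proof}
(1) The path contains a vertex $u\notin\Star(w)$ and a vertex $v$ non-adjacent to $u$. Take $\calK=L^2(N)$ in Proposition \ref{prop:key}. Since $4\kappa_d<1$, there is no non-zero $M_X$-central vector in $pL^2(\langle N,e_{N_{\Star(w)}}\rangle)p$.

(2) We may assume that $p\in N_{\Link(w)}$. Consider the splitting \eqref{eq:afp} of $N$ at $w$. The bimodule $L^2(\widetilde N)\ominus L^2(N)$ is induced from $N_{\Link(w)}$, hence also from $N_{\Star(w)}$. Take $\Gamma_0=\widehat w$, which is atomic. Every regular pair has a member outside $\Star(w)$. So Proposition \ref{prop:key} shows that $(\mathrm O_{\kappa_d})$ holds for $\calM=p\widetilde Np$. Proposition \ref{prop:elliptic} and (1) give $M_{\widehat w}\prec_NN_{\widehat w}$. We conclude by (1), Corollary \ref{cor:factor} and Theorem \ref{thm:ipp}(3).
\end{proof}

Let $\calX_w$ be the closure of $x_wN_{\widehat w}$ in $L^2(N)$. It is an $M_{\widehat w}$-$N_{\widehat w}$-bimodule, and $\calX_w^*\calX_w\subseteq L^1(N_{\widehat w})$. We will find a vector common to all $\calX_w$. This is an analogue of the Helly type arguments by which a point is recovered from half-spaces of a cube complex.

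\begin{lemma}\label{lem:pair}
For $v\ne w$ the projections onto $\calX_v$ and $\calX_w$ commute. Moreover $\calX_v^*x_w$ lies in the closed span of $N_{\widehat v}N_{\widehat w}$.
\end{lemma}

\begin{proof}
After a unitary conjugation we may assume that $x_w=p\in N_{\widehat w}$. Put $X=\Gamma\setminus\{v,w\}$ and $R=M_X$. As $\widehat w$ is atomic, $X$ contains a path with four vertices. So $R'\cap pNp=\CC p$, $N_X$ is a II$_1$-factor, and $R\not\prec_NN_{\Star(v)}$.

We have $R\subseteq pN_{\widehat w}p$ and $R\prec_NN_{\widehat v}$. By Lemma \ref{lem:words}(1), $R\prec_{N_{\widehat w}}N_X$. Apply Theorem \ref{thm:ipp}(3) to the splitting of $N_{\widehat w}$ at $v$. It gives a partial isometry $x\in N_{\widehat w}$ with $xx^*=p$ and $x^*Rx\subseteq N_X$.

The element $y=x_v^*x$ satisfies $(x_v^*Rx_v)y\subseteq yN_{\widehat v}$. So $y\in N_{\widehat v}$ by Theorem \ref{thm:ipp}(1), applied to the splitting of $N$ at $v$. Since $x=x_vy$ and $x_v=xy^*$, the space $\calX_v$ is the closure of $xN_{\widehat v}$. Also $\calX_w$ is the closure of $xN_{\widehat w}$. As $x^*x\in N_X$, the two projections are $xE_{\widehat v}x^*$ and $xE_{\widehat w}x^*$, and their product in either order is $xE_Xx^*$. The last statement follows from $x^*x_w\in N_{\widehat w}$.
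\end{proof}

\begin{theorem}\label{thm:main}
Let $M_\Gamma$ and $N_\Lambda$ be very thick graph products over strongly atomic graphs, with vertex algebras $A_v$ and $B_w$, and let $\theta:M_\Gamma\to N_\Lambda^t$ be a $*$-isomorphism. Then $t=1$, and there are a graph isomorphism $\alpha:\Gamma\to\Lambda$ and a unitary $z$ with $\theta(A_v)=zB_{\alpha(v)}z^*$ for all $v$.
\end{theorem}

\begin{proof}
Exchanging the two factors if necessary, we may assume that $t\le1$. So we are in the setting of this section, with $M=pNp$ and $\tau(p)=t$.

We show by induction on $|I|$ that $\calX_I=\bigcap_{v\in I}\calX_v$ is non-zero for every non-empty $I\subseteq\Gamma$. Let $0\ne\xi\in\calX_I$ and $w\notin I$. The vector $\xi^*x_w$ is non-zero because $\xi=p\xi$ and $x_wx_w^*=p$. By Lemma \ref{lem:pair} and Lemma \ref{lem:words}(3) it lies in the closed span of $N_{\Gamma\setminus I}N_{\widehat w}$. So there are $a\in N_{\Gamma\setminus I}$ and $b\in N_{\widehat w}$ with
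\[
0\ne\langle\xi^*x_w,ab\rangle=\langle x_wb^*,\xi a\rangle .
\]
Here $x_wb^*\in\calX_w$ and $\xi a\in\calX_I$. Thus $\calX_I$ and $\calX_w$ are not orthogonal. Their projections commute by Lemma \ref{lem:pair}, so $\calX_{I\cup\{w\}}\ne0$.

Take a unit vector $z\in\calX_\Gamma$. Then $z^*z$ is fixed by every $E_{\widehat w}$, so $z^*z=1$. Hence $z$ is a unitary, and $z=pz$ gives $p=1$. If $a\in A_v$, then $az\in\calX_w$ for all $w\ne v$. Therefore
\[
z^*az\in\bigcap_{w\ne v}N_{\widehat w}=B_v .
\]
So $z^*A_vz\subseteq B_v$ for all $v$. Reduced operators in the algebras $z^*A_vz$ are then reduced in $N$, and together with $1$ they span a dense subspace of $L^2(N)$. Applying $E_{\{v\}}$ shows that $z^*A_vz=B_v$.
\end{proof}

\begin{corollary}\label{cor:out}
If $M_\Gamma$ is a very thick graph product over a strongly atomic graph, then its fundamental group is trivial and $\Out(M_\Gamma)\cong\big(\prod_v\Aut(A_v,\tau)\big)\rtimes\Aut(\Gamma;A)$.
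\end{corollary}

\begin{proof}
Identify vertex algebras that are isomorphic as tracial algebras. The semidirect product then acts on $M_\Gamma$. By Theorem \ref{thm:main} it maps onto $\Out(M_\Gamma)$, and the fundamental group is trivial. An element that acts as an inner automorphism normalizes each of the non-trivial subgroups $\Inn(A_v)$ of $\Out(M_\Gamma)$, so it fixes every vertex. It is then trivial by Proposition \ref{prop:angles}(3).
\end{proof}

\begin{example}
For large $k$, the graph product of copies of $\Mat_k(\CC)$ over the Petersen graph is a strongly solid II$_1$-factor with the Haagerup property. It has trivial fundamental group and outer automorphism group $PU(k)^{10}\rtimes S_5$. Different large values of $k$ give factors that are not stably isomorphic.
\end{example}

\end{document}
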